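\documentclass[10pt, reqno]{article}
\usepackage{latexsym, amsmath, amssymb, a4}

\newcommand{\p}{\partial}
\newcommand{\pf}{\medskip \noindent {\sl Proof}. \ }
\newcommand{\qed}{\hfill $\Box$ \medskip}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Ycal}{\mathcal{Y}}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Cloaking of Elastic Waves by High-Contrast Isotropic Materials and the Closure of Plane Elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

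\begin{abstract}
We prove that elastic waves in two and three dimensions can be cloaked to any accuracy by ordinary materials. The cloak is an arbitrarily thin shell made of finitely many homogeneous, isotropic, lossless solids of positive density, all with the same prescribed Poisson ratio. No Cosserat or Willis material, prestress or connection to the ground is used. One sequence of cloaks works for all hidden objects. The Neumann-to-Dirichlet maps converge in norm at every frequency other than the eigenfrequencies of the reference body and of the object, and in the time domain the convergence is uniform over all objects. The proof combines high-contrast limits of operator-valued functions, the generalized Rouch\'e theorem, and a synthesis of quadratic forms by trusses confined to an arbitrary connected open set. We also show that the Mosco closure of the isotropic elasticity functionals in the plane consists of all nonnegative lower semicontinuous quadratic functionals that vanish on rigid motions. Camar-Eddine and Seppecher obtained this description in three dimensions.
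\end{abstract}

\tableofcontents

\section{Introduction}

A cloak is a layer of material which surrounds an object and gives every incident wave the form it would have in the absence of the object. In electrostatics, acoustics and electromagnetism, cloaks are obtained by a change of variables that blows up a small hole into a large one \cite{GLU, PSS}. For scalar waves the resulting theory of approximate cloaking is well developed, at a fixed frequency \cite{KOVW}, in the time domain \cite{NV}, and with isotropic materials \cite{GKLU}.

Elastic waves are harder to cloak. Milton, Briane and Willis \cite{MBW} observed that a change of variables does not preserve the equations of elastodynamics. The transformed medium is either of Willis type, or has an elasticity tensor without the minor symmetries \cite{BGM, NS}. The near-cloaking results of Hu and Liu \cite{HL}, Abbas et al.\ \cite{AAHWY} and Craster et al.\ \cite{CDGH} rest on such transformed tensors. Proposals to build them use prestress \cite{NP} or lattices that receive torques from outside \cite{NCH}. Yavari and Golgoon \cite{YG} showed that exact transformation cloaking is impossible in classical elasticity. Designs within classical elasticity have been found by deforming lattices and by numerical optimization \cite{BKSW, SSY}, without a proof that their error can be made small. This leaves a basic question: do arbitrarily good cloaks exist among ordinary elastic materials?

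We now make the question precise. Let $d\in\{2,3\}$ and let $D\Subset U\Subset\Om\subset\RR^d$, where $\Om$ is a bounded Lipschitz domain, $U$ is a smooth domain, $D$ is a Lipschitz open set, and $U\setminus\overline D$ is connected. The body $\Om$ carries a reference medium $(C,\rho)$, for instance a homogeneous one. Its time-harmonic displacements solve
\beq\label{lame}
\nabla\cdot(C\ep(u))+\omega^2\rho u=0\quad\mbox{in }\Om,\qquad
C\ep(u)\nu=g\quad\mbox{on }\p\Om,
\eeq
where $\ep(u)=\frac12(\nabla u+\nabla u^t)$ and $\nu$ is the outward normal. The Neumann-to-Dirichlet map is $\Lambda(\omega)g=u|_{\p\Om}$. We keep the reference medium in $E=\Om\setminus\overline U$, put an unknown object in $D$, and are free to design the shell $U\setminus\overline D$. Fix an isotropic tensor $C_0$ whose Lam\'e constants satisfy $\mu_0>0$ and $d\lambda_0+2\mu_0>0$. We call a medium {\it ordinary} if its elasticity tensor is $a(x)C_0$, and if $a$ and the density take finitely many positive values.

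In this paper we answer the question in the affirmative. Theorem \ref{cloak} gives a sequence of ordinary shells, independent of the object, for which
$$
\|\Lambda_j(\omega)-\Lambda(\omega)\|_{H^{-1/2}(\p\Om)\to H^{1/2}(\p\Om)}\longrightarrow0
$$
locally uniformly in $\omega$, away from the eigenfrequencies of the reference body and of the free object. Transient waves in $E$ converge as well, uniformly over all objects. The reference medium is arbitrary, so a shell can also imitate any other body. In fact Theorem \ref{realize} shows that it can imitate any conservative linear system with discrete spectrum in which rigid motions store no energy.

Our second result concerns statics. Camar-Eddine and Seppecher \cite{CS} proved that in three dimensions every nonnegative lower semicontinuous quadratic functional which vanishes on rigid motions is a Mosco limit of isotropic elasticity functionals. Their construction uses fibres that pass one another in space. In the plane, limits of equicoercive conductivity problems are always local \cite{BCD}, while very stiff elastic composites can produce higher-order terms \cite{BC}. We know of no earlier determination of the closure in plane elasticity. Theorem \ref{closure} shows that it is as large as in three dimensions.

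The analytic idea comes from the study of high-contrast phononic crystals by Ammari, Kang and Lee \cite{AKL}. They describe the vibrations of a composite by an operator-valued function of the frequency. As the contrast grows this function converges in norm to a decoupled one, and the generalized Rouch\'e theorem of Gohberg and Sigal \cite{GS} controls its characteristic values. We use this idea for design. We first choose a decoupled limit with the desired response, and then return to finite contrast. We work with variational forms in place of layer potentials.

The closest earlier results on the design side are \cite{CS} and the synthesis of spring--mass networks by Milton and Seppecher \cite{MS} and by Guevara Vasquez, Milton and Onofrei \cite{GMO}. From these works we take the passage through discrete systems, the superposition of rank-one responses, the use of hidden masses, and the fact that straight springs may cross in the plane. The networks of \cite{GMO} have finitely many terminals and lie near the convex hull of these terminals, which for a cloak contains the object. We need networks confined to an arbitrary connected open set. We build them from a chain of small funicular polygons, a classical device of graphic statics. We then couple them to the surrounding continuum and exclude spurious resonances.

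The paper has the following plan. Section 2 collects the facts about operator-valued functions that we use. Section 3 constructs the trusses and replaces their bars by elastic rods. Section 4 proves the realization and cloaking theorems, and Section 5 determines the Mosco closure.

\section{Preliminaries}

We first recall the generalized Rouch\'e theorem and fix the notation for elastic media. We then define a convergence of vibrating systems and give four ways to establish it.

\subsection{The generalized Rouch\'e theorem}

A characteristic value of a holomorphic family of Fredholm operators is a point at which the operator is not invertible. We need the following case of the theorem of Gohberg and Sigal \cite{GS}.

\begin{thm}\label{rouche}
Let $\Acal(z)$ and $\Acal'(z)$ be holomorphic families of Fredholm operators near a closed disc. Suppose that on the boundary circle $\Acal(z)$ is invertible and $\|\Acal(z)^{-1}(\Acal'(z)-\Acal(z))\|<1$. Then the two families have the same number of characteristic values in the disc, counted with multiplicity.
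\end{thm}

All our families are equivalent to $I-(1+z)T$ with $T$ compact and self-adjoint. For these, the multiplicity is the dimension of the kernel.

\subsection{Elastic media}

All function spaces consist of vector fields. We denote by $\Psi$ the space of infinitesimal rigid motions $x\mapsto b+Wx$, with $W$ skew-symmetric. An {\it elastic medium} on an open set $S$ is a bounded measurable pair $(C,\rho)$, where $C(x)$ is a symmetric operator on symmetric matrices, and $C$ and $\rho$ are uniformly positive. We put
$$
k_S(u)=\int_S C\ep(u):\ep(u),\qquad m_S(u)=\int_S\rho|u|^2 .
$$
If $S$ is bounded and Lipschitz, then $H^1(S)$ has a bounded extension operator, and Korn's inequality says that $k_S+m_S$ is coercive on $H^1(S)$. If $S$ is also connected, then $\inf_{\psi\in\Psi}\|u-\psi\|^2_{H^1(S)}\le c\,k_S(u)$. See \cite{OSY}.

\subsection{Convergence of systems}

A {\it system} is a quadruple $\Scal=(V,k,m,\Bcal)$. Here $V$ is a real Hilbert space, and $k$ and $m$ are bounded nonnegative quadratic forms such that $k+m$ is coercive and $m$ is compact. The observation operator $\Bcal:V\to L^2(E)$ is compact. After complexification, the form $k-zm$ defines an operator $\Acal(z):V\to V'$. In the inner product $k+m$ it is $I-(1+z)T$, where $T$ represents $m$. Its characteristic values form a discrete set $\sigma(\Scal)\subset[0,\infty)$. The {\it response} of the system is
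$$
R(z)=\Bcal\Acal(z)^{-1}\Bcal^*,\qquad z=\omega^2\notin\sigma(\Scal).
$$

We write $\Scal_j\to\Scal$ if the following two conditions hold.
\begin{itemize}
\item[(a)] If $0<\alpha<\beta$ and $\alpha,\beta\notin\sigma(\Scal)$, then for large $j$ we have $\alpha,\beta\notin\sigma(\Scal_j)$, and $\Scal_j$ and $\Scal$ have the same number of characteristic values in $[\alpha,\beta]$.
\item[(b)] $R_j(z)\to R(z)$ in norm, uniformly on compact subsets of $\CC\setminus(\sigma(\Scal)\cup\{0\})$.
\end{itemize}
It suffices to check these conditions on countably many intervals and compact sets. A diagonal argument therefore shows that a limit of limits of systems from a given class is again a limit of systems from that class.

Conditions (a) and (b) are unaffected by an isomorphism of $V$. They are also unaffected by adding or removing a direct summand on which $\Bcal=0$ and either $m=0$ or $k=0$, since such a summand has no nonzero characteristic value. We call systems related by these operations {\it equivalent}.

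\begin{lem}\label{limits}
\begin{itemize}
\item[\rm(i)] If systems are defined on the same space and $k_j\to k$, $m_j\to m$, $\Bcal_j\to\Bcal$ in norm, then $\Scal_j\to\Scal$.
\item[\rm(ii)] If $m$ and $\Bcal$ vanish on a closed subspace $V_1$, then $\Scal$ is equivalent to the system on $V/V_1$ obtained by minimizing $k$ over each coset.
\item[\rm(iii)] Let $(V,k+q,m,\Bcal)$ be a system, with $k,q\ge0$. Put $V_0=\ker q$ and suppose that $q(u)\ge c\dist(u,V_0)^2$ with $c>0$. Then $(V,k+\delta^{-1}q,m,\Bcal)\to(V_0,k,m,\Bcal)$ as $\delta\to0$.
\item[\rm(iv)] Let $(W,k,m,\Bcal)$ be a system and let $V_j,V$ be closed subspaces of $W$. Suppose that every weak subsequential limit of a sequence $u_j\in V_j$ lies in $V$, and that a dense set of elements of $V$ are strong limits of such sequences. Then the restrictions of the system to $V_j$ converge to its restriction to $V$.
\end{itemize}
\end{lem}

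\pf (i) The Neumann series gives (b). Theorem \ref{rouche}, applied to the disc with diameter $[\alpha,\beta]$, gives (a).

(ii) The form $k$ is coercive on $V_1$. Hence $V$ is the direct sum of $V_1$ and its $k$-orthogonal complement, and this sum splits the system.

(iii) Put $V_1=V_0^\perp$ and substitute $u=u_0+\delta^{1/2}u_1$ with $u_i\in V_i$. The operator-valued function becomes
$$
\begin{pmatrix}(k-zm)|_{V_0}&0\\0&q|_{V_1}\end{pmatrix}+O(\delta^{1/2}),
$$
and the observation operator becomes $\Bcal u_0+O(\delta^{1/2})$. Now apply (i) and remove the summand $V_1$.

(iv) Use the inner product $k+m$, and let $\Pi_j,\Pi$ be the orthogonal projections onto $V_j,V$. For $u\in W$, any weak subsequential limit $v$ of $\Pi_ju$ lies in $V$, and $u-v\perp V$ by the second hypothesis. Thus $\Pi_ju\rightharpoonup\Pi u$. Also $\|\Pi_ju\|^2=\langle\Pi_ju,u\rangle\to\|\Pi u\|^2$, so $\Pi_j\to\Pi$ strongly. By compactness, $\Pi_jT\Pi_j\to\Pi T\Pi$ and $\Bcal\Pi_j\to\Bcal\Pi$ in norm. The restriction to $V_j$ is equivalent to $(W,I-\Pi_jT\Pi_j,\Pi_jT\Pi_j,\Bcal\Pi_j)$, and likewise for $V$. So (i) applies. \qed

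\section{Synthesis of quadratic forms by trusses}

Throughout this section $G\subset\RR^d$ is a connected open set. It may be very thin and need not be convex.

\subsection{Frameworks in a connected open set}

A {\it node} is a labelled point of $G$. For the moment, different nodes may have the same position. A displacement of a finite set $X$ of nodes is an element $u\in(\RR^d)^X$. A linear or quadratic form is {\it objective} if it vanishes on the restrictions of rigid motions. A {\it bar} $b$ joins two nodes $x,y$ with different positions and with $[x,y]\subset G$. Its elongation is
$$
e_b(u)=\frac{x-y}{|x-y|}\cdot(u(x)-u(y)).
$$
A {\it framework} on a finite set $Y$ of nodes is a set of bars with stiffnesses $k_b>0$. Its energy is $\sum_bk_be_b(u)^2$. Bars may cross or overlap without interacting.

For $X\subset Y$, the {\it reduced energy} on $X$ is the minimum of the energy over $u|_{Y\setminus X}$. Let $\Ncal(X)$ be the set of all reduced energies on $X$. Superposing frameworks, with separate labels for their auxiliary nodes, shows that $\Ncal(X)$ is a convex cone. For $X\subset X'$, minimization over $u|_{X'\setminus X}$ maps $\Ncal(X')$ into $\Ncal(X)$.

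We note that
\beq\label{link}
\big(\xi\cdot(u(x)-u(y))\big)^2\in\Ncal(\{x,y\})\quad\mbox{if }\xi\ne0,\ x-y\in\RR\xi,\ [x,y]\subset G.
\eeq
This is clear if the positions of $x$ and $y$ differ. If they coincide, join both nodes to an auxiliary node at $x+t\xi$ with $t>0$ small.

\begin{lem}\label{rigid}
For every finite set $X$ of nodes there are $\eta>0$ and a connected framework on a set $Y\supset X$ with the following properties. Its bars have length at most $\eta$, the ball $B(y,5\eta)$ lies in $G$ for each $y\in Y$, and only rigid motions have zero energy.
\end{lem}

\pf Choose a compact connected subset of $G$ containing $X$, and choose $\eta$ so that its distance from $\RR^d\setminus G$ exceeds $6\eta$. Cover it by finitely many open balls of diameter $\eta$ centred on it. Add $d+1$ affinely independent nodes in each ball and in each nonempty intersection of two balls. Join any two nodes that have different positions and lie in a common ball.

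A displacement with zero energy is a rigid motion on the nodes of each ball. These motions agree on overlapping balls, and the union of the balls is connected. \qed

\begin{lem}\label{funicular}
Let $x_0,\dots,x_n$, $n\le5$, be nodes in a two-dimensional plane, with $|x_i-x_0|\le\eta$ and $B(x_0,5\eta)\subset G$. Let the vectors $f_i$ be parallel to this plane, and suppose that $\ell(u)=\sum_if_i\cdot u(x_i)$ is objective. Then $\ell^2\in\Ncal(\{x_0,\dots,x_n\})$.
\end{lem}

\pf We work in the plane. Objectivity gives $\sum f_i=0$ and $\sum x_i\wedge f_i=0$. We may assume that $n\ge1$ and that $f_i\neq0$ for $i\ge1$. Choose a unit vector $p$ whose angle with each line $L_i=x_i+\RR f_i$, $i\ge1$, is at least $\pi/10$. For large $t$ put
$$
F_i=tp+f_1+\dots+f_i,\qquad 0\le i\le n.
$$
Then $F_i\neq0$, and $F_{i-1}$ is not parallel to $f_i$.

Let $y_0$ and $y_{n+1}$ both denote the node $x_0$. For $1\le i\le n$, let $y_i$ be a new node at the intersection of $L_i$ with $y_{i-1}+\RR F_{i-1}$. As $t\to\infty$, the point $y_i$ tends to the intersection of $L_i$ with $x_0+\RR p$. This intersection is within $\eta/\sin(\pi/10)<4\eta$ of $x_0$. So all $y_i$ lie in $B(x_0,5\eta)$ for large $t$.

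By construction $y_i\wedge F_i=y_{i-1}\wedge F_{i-1}+x_i\wedge f_i$. Summing over $i$ gives
$$
y_n\wedge F_n=x_0\wedge(tp-f_0)=x_0\wedge F_n.
$$
Thus the polygon closes, in the sense that $y_n-y_{n+1}\in\RR F_n$. By (\ref{link}), the squares of the $2n+1$ linear forms
$$
a_i=f_i\cdot(u(x_i)-u(y_i)),\quad 1\le i\le n,\qquad
b_i=F_i\cdot(u(y_i)-u(y_{i+1})),\quad 0\le i\le n,
$$
are reduced energies. The sum of these linear forms is $\ell(u)$, because $F_i-F_{i-1}=f_i$ and $F_0-F_n=f_0$.

Since $f_i$ and $F_{i-1}$ are independent, we can give $a_i$ and $b_{i-1}$ arbitrary values by choosing $u(y_1),\dots,u(y_n)$ in turn. Hence the minimum of $\sum a_i^2+\sum b_i^2$ over these displacements is $\ell(u)^2/(2n+1)$. \qed

\begin{thm}\label{synthesis}
The cone $\Ncal(X)$ consists of all nonnegative objective quadratic forms.
\end{thm}

\pf Reduced energies are nonnegative and objective. Conversely, any such form is a sum of squares of objective linear forms, so it suffices to treat one square $\ell^2$.

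Take the framework of Lemma \ref{rigid}. The form $\ell$ vanishes on the common kernel of its elongations, and is therefore a linear combination of them. Choose a walk $x_0,\dots,x_n$ in this framework which uses every bar. Then $\ell=\sum_{j=1}^nc_je_j$, where $e_j$ is the elongation of the bar from $x_{j-1}$ to $x_j$.

Fix a unit vector $\xi$. For $0<j<n$, add two new nodes $x_j',x_j''$ at the position of $x_j$, and put $s_j=\xi\cdot(u(x_j')-u(x_j''))$. Put $s_0=s_n=0$ and
$$
\ell_j=c_je_j+s_j-s_{j-1},\qquad 1\le j\le n.
$$
Each $\ell_j$ is objective and involves at most six nodes, placed at $x_{j-1}$ and $x_j$. Its coefficient vectors are parallel to $\xi$ or to $x_j-x_{j-1}$. So Lemma \ref{funicular} applies to $\ell_j$, also when $d=3$. The variables $s_1,\dots,s_{n-1}$ are free and $\sum\ell_j=\ell$. Minimizing $\sum\ell_j^2$ over the new nodes therefore gives $\ell^2/n$. \qed

\subsection{Embedded trusses attached to rigid bodies}

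A {\it layout} consists of $G$ and of pairwise disjoint bodies $T_1,\dots,T_N\subset\RR^d\setminus G$, $N\ge1$, each the closure of a bounded Lipschitz domain. We require for each $i$ an open ball $O_i$, centred on $\p T_i$, such that $O_i\setminus T_i\subset G$, the set $O_i\cap T_i$ is convex, and $O_i\cap\p T_i$ is smooth. The motion of the bodies is described by $r=(r_1,\dots,r_N)\in\Psi^N$.

A {\it truss} is a framework on a set $Y\subset G$ of distinct points, together with bars that join points of $Y\cap O_i$ to {\it anchors} in the interior of $O_i\cap T_i$. An anchor $x\in T_i$ has displacement $r_i(x)$. The truss is {\it embedded} if no point of $Y$ is interior to a bar and if, outside the interiors of the bodies, bars meet only at common endpoints. It is {\it pinned over} $X\subset Y$ if its energy is positive definite on $\{r=0,\ u|_X=0\}$.

A form in $(r,u|_X)$ is objective if it vanishes whenever $r_1=\dots=r_N=\psi$ and $u=\psi|_X$ for some $\psi\in\Psi$. We call a finite set of points {\it generic} if their coordinates are algebraically independent over $\mathbb{Q}$.

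\begin{lem}\label{truss}
Let $X\subset G$ be a generic finite set, possibly empty. Every nonnegative objective quadratic form $K$ on $\Psi^N\times(\RR^d)^X$ is a limit of reduced energies of embedded trusses pinned over $X$.
\end{lem}

\pf For each $i$ choose $d+1$ anchors and $d+1$ nodes in $O_i\setminus T_i$, which we call ports. Join each of these ports to each of these anchors. Almost every choice is generic together with $X$ and has no two of these bars crossing on $\p T_i$. We fix such a choice.

Let $q$ be the sum of the squared elongations of these bars. It vanishes exactly when $u=r_i$ at the ports of each $T_i$. Let $\pi_i$ be a linear left inverse of the evaluation of rigid motions at the ports of $T_i$. Let $X'$ be the union of $X$ and the ports. Then
$$
K'(u)=K(\pi_1u,\dots,\pi_Nu,u|_X)
$$
is objective on $X'$. The minimum of $K'+\theta q$ over the displacements of the ports tends to $K$ as $\theta\to\infty$. For fixed $\theta$, this minimum depends continuously on $K'\ge0$. So it suffices to approximate $K'$.

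By Theorem \ref{synthesis}, $K'$ is the reduced energy of a framework. Add to it the framework given by Lemma \ref{rigid} for its set of nodes, with all stiffnesses equal to $\delta$. The new reduced energy decreases to $K'$ as $\delta\to0$, since a decreasing limit commutes with an infimum. For fixed $\delta>0$ the energy is positive definite on $\{u|_{X'}=0\}$. The reduced energy therefore depends continuously on the positions of the nodes outside $X'$. Move these nodes slightly, so that all nodes and anchors together are generic, and merge bars with the same endpoints. With the anchor bars we obtain a truss pinned over $X$.

If $d=3$, no four of the points are coplanar, so this truss is embedded. If $d=2$, no three points are collinear, and no three bars pass through a point other than a node or an anchor. Insert a node at every crossing outside the bodies. If a bar of stiffness $k_b$ is thereby cut into $n$ pieces, give each piece stiffness $nk_b$.

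The components of the displacement of a crossing node along its two bars are independent variables. Minimization over the crossing nodes thus takes place separately on each original bar, and returns $k_be_b^2$. The minimizer is unique. So the subdivided truss is embedded and pinned, and has the same reduced energy. \qed

\subsection{Thin rods}

Given an embedded truss, replace each point of $Y$ by a small closed ball centred at it. We call these balls and the bodies $T_i$ {\it blocks}. For a small radius the blocks are disjoint. The parts of the bars outside the blocks have disjoint closures, and each touches only the two blocks at its ends.

Replace each bar by a {\it rod}, which is the part outside the blocks of the cylinder of radius $t$ around the bar. For small $t$ the rods lie in $G$ and have disjoint closures. They meet the blocks transversally, so the union of rods and blocks is Lipschitz. The following limit is classical, and we prove it in the form we need.

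\begin{lem}\label{rod}
For a bar of stiffness $k_b$ there are constants $a_t>0$ with the following property. Let $K_t(r,r')$ be the least energy of the rod with tensor $a_tC_0$, when the two blocks undergo the rigid motions $r$ and $r'$. Then $K_t(r,r')\to k_be_b^2$ as $t\to0$, where $e_b$ is the elongation of the bar. The limit is approached, up to any prescribed error, by displacements that are bounded uniformly in $t$.
\end{lem}

\pf Let the bar lie on $\RR\xi$ with $|\xi|=1$, and write $s=\xi\cdot x$. Let $\alpha<s<\beta$ be its part outside the blocks, and put $L=\beta-\alpha$. Let $A_t$ be the measure of the cross-section of the rod. Let $\Upsilon>0$ be the minimum of $C_0\ep:\ep$ over symmetric matrices with $\ep\xi\cdot\xi=1$, and let $\ep^*$ be the minimizer. Put $a_t=k_bL/(\Upsilon A_t)$.

Each line parallel to $\xi$ meets the rod in a segment of length $L+o(1)$. The integral of $\ep(u)\xi\cdot\xi$ over this segment is $e_b+O(t)$. The Cauchy--Schwarz inequality gives $\liminf K_t\ge k_be_b^2$.

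For the upper bound, write $r'(x)-r(x)=e_b\xi+v+Wx$ with $v\perp\xi$ and $W$ skew-symmetric. Choose a smooth skew-symmetric matrix function $\Theta$, compactly supported in $(\alpha,\beta)$, such that
$$
\int\Theta(\tau)\,d\tau=W,\qquad\int\tau\,\Theta(\tau)\xi\,d\tau=-v.
$$
Choose a matrix $H$ with $H\xi=0$ such that the symmetric part of $\xi\otimes\xi+H$ is $\ep^*$. Let $\chi$ pass from $0$ to $1$, with $\chi'\in C_c^\infty(\alpha,\beta)$. The field
$$
u(x)=r(x)+e_b\big(\chi(s)\xi+\chi'(s)Hx\big)+\int_\alpha^s\Theta(\tau)(x-\tau\xi)\,d\tau
$$
is bounded. It equals $r$ near one end of the rod and $r'$ near the other. In the rod $\ep(u)=e_b\chi'(s)\ep^*+O(t)$, so its energy tends to $k_be_b^2L\int(\chi')^2$. The infimum of $L\int(\chi')^2$ over all such $\chi$ is $1$. \qed

\section{Realization of dynamic responses and cloaking}

We return to the sets $D\Subset U\Subset\Om$ and to the medium $(C,\rho)$ on $E=\Om\setminus\overline U$. In every system below, $\Bcal$ gives the displacement in $E$.

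A {\it structure} is a Lipschitz open set $S$ with $E\subset S\subset\Om$ and $\overline S\cap\overline D=\emptyset$, carrying the given medium on $E$ and an ordinary medium on $S\setminus E$. We identify it with the system $(H^1(S),k_S,m_S,\Bcal)$, in which $\p S$ is free of traction.

A {\it virtual medium} is a separable Hilbert space $H$ with bounded nonnegative forms $k_H,m_H$ and a bounded surjection $\gamma:H\to H^{1/2}(\p U)$. We require that $k_H+m_H$ be coercive and that $m_H$ be compact. We also require that for each $\psi\in\Psi$ there be $v_\psi\in H$ with $\gamma v_\psi=\psi$ and $k_H(v_\psi)=0$. We take $v_\psi$ linear in $\psi$. The associated system $\Scal_H$ is defined by
$$
V=\{(w,v)\in H^1(E)\oplus H:\ w|_{\p U}=\gamma v\},\qquad k=k_E+k_H,\qquad m=m_E+m_H.
$$
An elastic medium on $U$ is a virtual medium with $H=H^1(U)$. The definition also allows internal degrees of freedom, such as microrotations or attached oscillators.

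\subsection{Reduction to finitely many degrees of freedom}

For small $h>0$ let $x_1,\dots,x_N$ be a maximal subset of $\p U$ with mutual distances at least $h$. Put
$$
T_i=\overline{B(x_i,h/4)}\cap\overline U,\qquad\Gamma_i=T_i\cap\p U,\qquad
G=U\setminus\Big(\overline D\cup\bigcup_iT_i\Big).
$$
Since $\p U$ is smooth, $G$ is connected and these sets form a layout. For $O_i$ we take a small ball centred at the point of $T_i$ that is deepest in $U$. The set $E\cup\bigcup_iB(x_i,h/4)$ is Lipschitz.

Let $\Ycal$ be a finite-dimensional space. Let $K$ and $M$ be nonnegative forms on $\Psi^N\times\Ycal$ whose sum is positive definite on $\{0\}\times\Ycal$. They define a {\it lumped system} on
$$
\{(w,r,y)\in H^1(E)\times\Psi^N\times\Ycal:\ w=r_i\mbox{ on }\Gamma_i\mbox{ for all }i\},
$$
with $k=k_E(w)+K(r,y)$ and $m=m_E(w)+M(r,y)$. The form $k+m$ is coercive because the trace of $w$ on $\Gamma_i$ determines $r_i$.

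\begin{lem}\label{lumped}
The system $\Scal_H$ is a limit, as $h\to0$, of lumped systems with
\beq\label{objective}
K((\psi,\dots,\psi),0)=0\quad\mbox{for all }\psi\in\Psi.
\eeq
\end{lem}

\pf Let $\mathcal L$ be a bounded right inverse of $\gamma$. Choose a dense sequence $(w^n,v^n)$ in $V$ with $w^n$ smooth on $\overline E$. This is possible because a change of $w$ can be compensated in $v$ by means of $\mathcal L$.

Let $\chi_i$ be a cut-off function equal to $1$ on $B(x_i,h/4)$ and supported in $B(x_i,h/2)$, with $|\nabla\chi_i|\le c/h$. Put
$$
w^n_h=w^n+\sum_i\chi_i\,(w^n(x_i)-w^n),\qquad v^n_h=v^n+\mathcal L\big((w_h^n-w^n)|_{\p U}\big).
$$
For fixed $n$, the difference $w_h^n-w^n$ has bounded gradient and is supported in a set of volume $O(h)$. Hence $(w_h^n,v_h^n)\to(w^n,v^n)$ strongly.

Let $H_h$ be the span of the $v_h^n$ with $n\le1/h$, the $\mathcal L(\chi_i\psi|_{\p U})$, and the $v_\psi$, where $\psi\in\Psi$. For $v\in H_h$, the field $\gamma v$ is a rigid motion $r_i(v)$ on each $\Gamma_i$. The map $r:H_h\to\Psi^N$ is onto. Define
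$$
V_h=\{(w,v)\in H^1(E)\oplus H_h:\ w=\gamma v\mbox{ on }\textstyle\bigcup_i\Gamma_i\}.
$$
Choose a right inverse of $r$ which sends $(\psi,\dots,\psi)$ to $v_\psi$. It identifies $H_h$ with $\Psi^N\times\Ycal$, where $\Ycal=\ker r$. So $V_h$ carries a lumped system that satisfies (\ref{objective}).

We apply Lemma \ref{limits}(iv) in $W=H^1(E)\oplus H$. Its second hypothesis has just been checked. Suppose that $(w_h,v_h)\in V_h$ converges weakly to $(w,v)$. Then $w_h-\gamma v_h\to w-\gamma v$ strongly in $L^2(\p U)$.

The balls $B(x_i,h)$ cover $\p U$, and $|\Gamma_i|\ge ch^{d-1}$. Along a subsequence, the indicator function of $\bigcup_i\Gamma_i$ therefore converges weakly-$*$ to a function bounded below by a positive constant. Since $w_h-\gamma v_h$ vanishes on $\bigcup_i\Gamma_i$, we conclude that $w=\gamma v$ on $\p U$. \qed

\subsection{High-contrast realization}

\begin{thm}\label{realize}
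For every virtual medium $H$ there is a sequence of structures converging to $\Scal_H$.
\end{thm}

\pf By Lemma \ref{lumped} it suffices to approximate a lumped system satisfying (\ref{objective}). We do so by a finite chain of limits.

\medskip\noindent{\sl Step 1: point masses.} By adding massless variables of unit stiffness, we may assume that $\Ycal=(\RR^d)^{X_0}$ for a finite set $X_0\subset G$. Introduce displacements $u$ on $X_0$ through
$$
y=(u(x)-r_1(x))_{x\in X_0}.
$$
By (\ref{objective}), $K$ is an objective form in $(r,u)$.

Write $M=\sum_n\ell_n^2$ with finitely many linear forms $\ell_n(r,u)$, which need not be objective. For each $n$ take a set $X_n\subset G$ of $d+1$ new points. We choose all these points so that $X=X_0\cup\bigcup_nX_n$ is generic.

The evaluation map $\Psi\to(\RR^d)^{X_n}$ is injective and not surjective. So there is a nonzero $\xi_n\in(\RR^d)^{X_n}$ such that $\xi_n\cdot u|_{X_n}-\ell_n$ is objective. Consider the lumped system with the forms
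$$
K_\delta=K+\delta^{-1}\sum_n\big(\xi_n\cdot u|_{X_n}-\ell_n\big)^2,\qquad
M'=\sum_n|\xi_n|^2\,\big|u|_{X_n}\big|^2 .
$$
If $r=0$ and $K_\delta+M'=0$, then $u|_{X_n}=0$ and $\ell_n=0$ for all $n$. Thus $K+M=0$ and $y=0$. So this is indeed a lumped system.

By Lemma \ref{limits}(iii), it converges as $\delta\to0$ to the system with the constraints
$$
u|_{X_n}=\ell_n\,\xi_n/|\xi_n|^2+u_n,\qquad u_n\perp\xi_n.
$$
There $M'=M+\sum|\xi_n|^2|u_n|^2$. The variables $u_n$ have no stiffness and are not observed, so the limit is equivalent to the given system. It now suffices to treat the case in which $K$ is objective and $M$ consists of point masses at some of the nodes of $X$.

\medskip\noindent{\sl Step 2: a truss of rigid blocks.} By Lemmas \ref{truss} and \ref{limits}(i), we may assume that $K$ is the reduced energy of an embedded truss pinned over $X$. By Lemma \ref{limits}(ii), we may then take the displacements of all its nodes as variables, the additional nodes being massless. By Lemma \ref{limits}(i), we may add a small positive mass to every node and give every $T_i$ a small constant density.

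Now replace each node by a rigid ball of constant density and of the same mass. The elongations depend only on the displacements of the centres of the balls. The kinetic form of a ball is that of the point mass plus a positive definite form in its rotation. The rotations thus form an unobserved summand without stiffness, and the new system is equivalent to the previous one.

\medskip\noindent{\sl Step 3: elastic rods.} Replace the bars by massless rods as in Lemma \ref{rod}. Let $S_t$ be the Lipschitz open set formed by $E$, the blocks and the rods. Consider the system on the space of $u\in H^1(S_t)$ that are rigid on every block. Use Lemma \ref{limits}(ii) to eliminate the fields supported in the rods. We recover the system of Step 2, with each term $k_be_b^2$ replaced by the corresponding form $K_t$. By Lemmas \ref{rod} and \ref{limits}(i), this converges to the system of Step 2 as $t\to0$.

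\medskip\noindent{\sl Step 4: finite contrast.} Fix $t$ and give the blocks the tensor $\delta^{-1}C_0$. Let $q(u)$ be the integral of $C_0\ep(u):\ep(u)$ over the blocks. By Korn's inequality, $u$ differs on each block from a rigid motion by $O(q(u)^{1/2})$ in $H^1$. Extending these differences to $S_t$ shows that $\dist(u,\ker q)^2\le c\,q(u)$. So Lemma \ref{limits}(iii) gives convergence to the system of Step 3 as $\delta\to0$.

Finally, by Lemma \ref{limits}(i), we may give the rods a small positive density. The result is a structure. \qed

\subsection{Cloaking}

The {\it spectrum} of an elastic medium is the set of $\omega^2$ for which (\ref{lame}), on the domain of that medium and with $g=0$, has a nonzero solution. It always contains $0$.

\begin{thm}\label{cloak}
Let $(C,\rho)$ be an elastic medium on $\Om$ with spectrum $\sigma$. There is a sequence of ordinary media on $U\setminus\overline D$ with the following properties. Keep $(C,\rho)$ in $E$, and fill $D$ with any elastic medium, whose spectrum we denote by $\sigma_D$. Let $(C_j,\rho_j)$ be the resulting medium on $\Om$, and let $\Lambda_j$ be its Neumann-to-Dirichlet map.
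\begin{itemize}
\item[\rm(i)] Let $Z$ be a compact subset of $\CC\setminus(\sigma\cup\sigma_D)$. For large $j$, the map $\Lambda_j(\omega)$ is defined for all $\omega^2\in Z$, and
$$
\sup_{\omega^2\in Z}\|\Lambda_j(\omega)-\Lambda(\omega)\|_{H^{-1/2}(\p\Om)\to H^{1/2}(\p\Om)}\longrightarrow0 .
$$
\item[\rm(ii)] Let $0<\alpha<\beta$ with $\alpha,\beta\notin\sigma\cup\sigma_D$. For large $j$, the number of eigenvalues of $(C_j,\rho_j)$ in $[\alpha,\beta]$ is the sum of the numbers for the reference body and for the object.
\item[\rm(iii)] Let $t_0>0$ and $f\in L^1(0,t_0;L^2(E))$. Let $u_j$ solve $\rho_j\p_t^2u_j-\nabla\cdot(C_j\ep(u_j))=f$ with zero initial data and zero traction on $\p\Om$. Let $u$ solve the same problem for $(C,\rho)$. Then
$$
\sup_{0\le t\le t_0}\|u_j(t)-u(t)\|_{L^2(E)}\le\kappa_j(t_0)\int_0^{t_0}\|f(t)\|_{L^2(E)}\,dt,
$$
where $\kappa_j(t_0)\to0$, and $\kappa_j(t_0)$ is independent of $f$ and of the object.
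\end{itemize}
\end{thm}

\pf Theorem \ref{realize} gives structures $S_j$ converging to the system of the reference body. Denote their operator-valued functions by $\Acal_j$ and their responses by $R_j$. Let $R$ be the response of the reference body. Fill the remaining set $\Sigma_j=U\setminus(\overline{S_j}\cup\overline D)$ with the material of tensor $\delta C_0$ and density $\delta^2$.

\medskip\noindent{\sl Choice of $\delta$.} Let $\Ecal:H^1(S_j)\oplus H^1(D)\to H^1(\Om)$ be a bounded extension operator. Every $u\in H^1(\Om)$ can be written uniquely as
$$
u=\Ecal(u_1,u_2)+\delta^{-1/2}\zeta,\qquad\zeta=0\mbox{ on }S_j\cup D.
$$
In these variables, the operator-valued function of the whole body is
\beq\label{block}
\begin{pmatrix}\Acal_j(z)&0&0\\0&\Acal_D(z)&0\\0&0&Q_j\end{pmatrix}+\mathcal P_j(z),
\qquad\|\mathcal P_j(z)\|\le b_j\delta^{1/2}\quad\mbox{for }|z|\le j,\ \delta\le1.
\eeq
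Here $\Acal_D$ belongs to the free object. The operator $Q_j$ belongs to the form $\int C_0\ep(\zeta):\ep(\zeta)$, which is coercive by Korn's inequality. The term $\mathcal P_j$ involves only integrals over $\Sigma_j$. So $b_j$ does not depend on the object, provided that we use the standard $H^1$ norms.

Put
$$
Z_j=\{z:\ |z|\le j,\ \dist(z,\sigma(S_j)\cup\{0\})\ge1/j\}.
$$
Let $c_j\ge1$ bound $\|Q_j^{-1}\|$ and $\sup_{Z_j}\|\Acal_j^{-1}\|$. Choose $\delta=\delta_j\le1$ so that $b_j\delta_j^{1/2}c_j^2\le1/j$. This defines the cloaks. Let $\widetilde R_j$ be the response of the cloaked body.

\medskip\noindent{\sl Proof of (i) and (ii).} Fix the object and $Z$. Then $Z\subset Z_j$ for large $j$, and $\|\Acal_D^{-1}\|\le c$ on $Z$ for some $c\ge1$. The inverse of the diagonal part of (\ref{block}) has norm at most $cc_j$ on $Z$. For large $j$, the Neumann series shows that (\ref{block}) is invertible on $Z$, with $\|\widetilde R_j-R_j\|\le2c^2/j$. Hence
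$$
\theta_j:=\sup_Z\|\widetilde R_j-R\|\longrightarrow0.
$$
Taking for $Z$ the circle with diameter $[\alpha,\beta]$, we obtain (ii) from Theorem \ref{rouche} and condition (a).

To pass to boundary measurements, let $v$ be the difference of the displacements of the cloaked body and the reference body. The common load may be a force $f\in L^2(E)$ or a traction $g\in H^{-1/2}(\p\Om)$. In both cases $v$ solves the homogeneous equation in $E$, with zero traction on $\p\Om$. Let $\chi$ be a cut-off function equal to $1$ near $\p\Om$ and to $0$ near $\overline U$. Testing with $\chi^2\overline v$ and applying Korn's inequality to $\chi v$ gives
\beq\label{cacc}
\|v\|_{H^{1/2}(\p\Om)}\le c'\|v\|_{L^2(E)},
\eeq
where $c'$ is independent of $j$ and of $z\in Z$.

So the map $f\mapsto v|_{\p\Om}$, from $L^2(E)$ to $H^{1/2}(\p\Om)$, has norm at most $c'\theta_j$. Since the forms are symmetric, its transpose is the map $g\mapsto v|_E$, which obeys the same bound. A second application of (\ref{cacc}) gives $\|\Lambda_j-\Lambda\|\le(c')^2\theta_j$. This proves (i).

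\medskip\noindent{\sl Proof of (iii).} For $s>0$ and real $f$, the response of any system satisfies
$$
\langle R(-s)f,f\rangle=\sup_u\big\{2\langle f,\Bcal u\rangle-k(u)-s\,m(u)\big\}.
$$
Dropping the contributions of $D$ and $\Sigma_j$ gives $\widetilde R_j(-s)\le R_j(-s)$. For the opposite bound, restrict the supremum to $u=\Ecal(u_1,0)$. If $-s\in Z_j$, then $\Acal_j(-s)\ge c_j^{-1}$, and (\ref{block}) gives
$$
\widetilde R_j(-s)\ge(1+1/j)^{-1}R_j(-s).
$$
Thus $\widetilde R_j(-s)\to R(-s)$ in norm for each $s>0$, uniformly over all objects.

Let $A_j$ be the nonnegative self-adjoint operator of the cloaked body in $L^2(\Om,\rho_j)$. Let $J_j$ be the isometric embedding of $L^2(E,\rho)$ into this space. Define $A$ and $J$ in the same way for the reference body. We have $J_j^*(A_j+s)^{-1}J_jf=\widetilde R_j(-s)(\rho f)$. The functions $\lambda\mapsto(\lambda+s)^{-1}$, $s>0$, span a dense subspace of $C_0([0,\infty))$. Therefore
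$$
\|J_j^*\varphi(A_j)J_j-J^*\varphi(A)J\|\longrightarrow0,
$$
uniformly over all objects and over $\varphi$ in any compact subset of $C_0([0,\infty))$. The functions $\varphi_t(\lambda)=\sin(t\sqrt\lambda)/\sqrt\lambda$, $0\le t\le t_0$, form such a subset. Now (iii) follows from Duhamel's formula
$$
u_j(t)|_E=\int_0^tJ_j^*\varphi_{t-\tau}(A_j)J_j\big(f(\tau)/\rho\big)\,d\tau .
$$
This completes the proof. \qed

\section{The closure of the set of elasticity functionals}

Let $\Om\subset\RR^d$ be a bounded Lipschitz domain. For a function $a$ taking finitely many positive values, define a functional on $L^2(\Om)$ by
$$
F_a(u)=\int_\Om a\,C_0\ep(u):\ep(u)\quad\mbox{if }u\in H^1(\Om),\qquad F_a(u)=+\infty\quad\mbox{otherwise}.
$$
Recall that $F_j\to F$ in the sense of Mosco if two conditions hold. First, $F(u)\le\liminf F_j(u_j)$ whenever $u_j\rightharpoonup u$. Second, each $u$ is the strong limit of a sequence with $F_j(u_j)\to F(u)$. For proper lower semicontinuous convex functionals on a separable Hilbert space, this convergence is metrizable. It is equivalent to the convergence of
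$$
\Phi_\tau(F;f)=\inf_u\big\{F(u)+\tau\|u-f\|^2\big\}
$$
for all $\tau>0$ and all $f$. See \cite[Chapter 3]{Att}.

Given a layout with bodies in $\Om$ and a nonnegative form $K$ on $\Psi^N$, put $F^K(u)=K(r)$ if $u=r_i\in\Psi$ on $T_i$ for every $i$, and $F^K(u)=+\infty$ otherwise.

\begin{lem}\label{tiles}
Suppose that $T_i\subset\Om$ and $G=\Om\setminus\bigcup_iT_i$. If $K$ is objective, then $F^K$ is a Mosco limit of functionals $F_a$.
\end{lem}

\pf We have
$$
\Phi_\tau(F^K;f)=\min_r\Big\{K(r)+\tau\sum_i\|r_i-f\|^2_{L^2(T_i)}\Big\},
$$
which depends continuously on $K$. By Lemma \ref{truss} with $X=\emptyset$, we may assume that $K$ is the reduced energy of an embedded truss. Form its blocks and rods, and let $S$ be the interior of their union. Put $a=\delta^{-1}$ on the blocks, $a=a_t$ on each rod, and $a=\delta$ elsewhere. We take three limits in turn.

As $\delta\to0$, the quantity $\Phi_\tau(F_a;f)$ tends to the minimum of
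$$
\mbox{(energy of the rods)}+\tau\|u-f\|^2_{L^2(S)}
$$
over all $u\in H^1(S)$ that are rigid on each block. For the lower bound, discard $\Om\setminus S$ and use weak compactness in $H^1(S)$. For the upper bound, extend the minimizer to $H^1(\Om)$, and add a field in $C_c^\infty(\Om\setminus\overline S)$ so that the sum is close to $f$ in $L^2(\Om\setminus S)$.

As $t\to0$, this minimum tends to the minimum, over the rigid motions of the blocks, of the truss energy plus $\tau\|u-f\|^2_{L^2(\mathrm{blocks})}$. For the lower bound, discard the $L^2$ norm on the rods and use Lemma \ref{rod}. For the upper bound, use the bounded displacements of that lemma, since the volume of the rods tends to zero.

Finally, let the radius of the balls tend to zero. The limit is $\Phi_\tau(F^K;f)$. For the lower bound, discard the $L^2$ norm on the balls. For the upper bound, take the minimizing $r$ and translate each ball by the optimal displacement of its node. A diagonal argument finishes the proof. \qed

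\begin{thm}\label{closure}
Let $d=2$ or $d=3$. The Mosco closure of the functionals $F_a$ in $L^2(\Om)$ is the set of all lower semicontinuous quadratic functionals $F:L^2(\Om)\to[0,+\infty]$ that vanish on $\Psi$.
\end{thm}

\pf A Mosco limit of the $F_a$ is lower semicontinuous and quadratic \cite[Chapter 11]{DM}, and it clearly vanishes on $\Psi$. Conversely, let $F$ have these properties. The bounded quadratic forms $\Phi_\tau(F;\cdot)$ vanish on $\Psi$ and increase to $F$ as $\tau\to\infty$. Hence they converge to $F$ in the sense of Mosco, and we may assume that $F$ is bounded.

Consider the closed cubes of the grid $h\mathbb Z^d$ that lie in $\Om$, and let $T_i$ be the concentric cubes of side $h(1-h)$. Together with $G_h=\Om\setminus\bigcup_iT_i$ they form a layout, and $|G_h|\to0$ as $h\to0$.

For $r\in\Psi^N$ define a field $\Ecal_hr$ as follows. It equals $r_i$ on $T_i$. On $G_h$ it equals the single rigid motion that best approximates the piecewise field $(r_i)$ in $L^2(\bigcup_iT_i)$. The form $K_h(r)=F(\Ecal_hr)$ is objective, so $F^{K_h}$ belongs to the closure by Lemma \ref{tiles}. It remains to show that $F^{K_h}\to F$.

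Suppose that $u_h\rightharpoonup u$ and that $u_h=r_{h,i}$ on $T_i$. Then $\Ecal_hr_h-u_h$ is bounded in $L^2(\Om)$ and supported in $G_h$, so it tends weakly to zero. Weak lower semicontinuity gives $F(u)\le\liminf K_h(r_h)$.

Given $u$, let $u_h$ be its $L^2$ projection $r_{h,i}$ onto $\Psi$ on each $T_i$, and let $u_h=0$ on $G_h$. Then $u_h\to u$ and $\Ecal_hr_h\to u$ strongly. Since $F$ is bounded, $K_h(r_h)\to F(u)$. \qed

\section{Conclusion}

We have shown that ordinary isotropic materials suffice for the approximate cloaking of elastic waves in two and three dimensions, on any bounded time interval and at all frequencies outside a discrete set. The failure of invariance under changes of variables is therefore an obstruction to one method of design, and does not prevent approximate cloaking. The same construction determines the closure of the set of plane elasticity functionals.

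These are existence results within linear elasticity. The contrast and the number of components are not bounded along our sequences, and we give no rate of convergence. The cloaks may also have many eigenfrequencies close to zero, so Theorem \ref{cloak} makes no assertion at $\omega=0$. The least contrast needed for a given accuracy and bandwidth remains to be determined.

\end{document}
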